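# Chvátal's toughness conjecture up to a squared logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chvátal conjectured in 1973 that every graph of sufficiently large constant toughness is Hamiltonian. We prove that toughness $C\log^2 n$ suffices for $n$-vertex graphs, where the best previous bound was of order $\sqrt n$. More strongly, $n$ can be replaced by twice the independence number. We also prove unconditionally, and in a sharper form, a theorem on randomly perturbed graphs that Aigner-Horev, Hefetz and Krivelevich derived from Chvátal's conjecture.

## 1. Introduction

Write $c(G)$ for the number of components of a graph $G$, $\alpha(G)$ for its independence number and $\delta(G)$ for its minimum degree. Logarithms are to base 2. A graph is *$t$-tough* if $|S|\ge t\,c(G-S)$ whenever $c(G-S)\ge2$. Every Hamiltonian graph is 1-tough. Chvátal [7] conjectured that, for some constant $t_0$, every $t_0$-tough graph on at least three vertices is Hamiltonian.

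**Previous results.** Bauer, Broersma and Veldman [5] showed that $t_0\ge 9/4$ is necessary. The conjecture is known for special classes, such as chordal graphs (see [14]) and large dense almost regular graphs [18]. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [9] proved Hamiltonicity under the stronger hypothesis of expansion.

For general $n$-vertex graphs, the best known sufficient toughness was $(1+o(1))\sqrt{n/2}$. This follows from a 1995 theorem of Bauer, Broersma, van den Heuvel and Veldman [4]; see the discussion in [6]. In terms of the independence number, the Chvátal–Erdős theorem [8] shows that toughness $\alpha(G)/2$ suffices.

Two recent papers obtain long cycles from smaller toughness. Segal and Verstraete [17] found cycles of length $\Omega(n^{1/20})$ in 15-tough graphs. Christoph, Hunter and Sudakov [6] found cycles of length $(1-o(1))n$ when the toughness is $\omega(\log^3 n)$.

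**New results.** We obtain a Hamilton cycle from less toughness than was needed for an almost spanning cycle.

**Theorem 1.** *There is an absolute constant $C$ such that every $(C\log^2 n)$-tough graph on $n\ge3$ vertices is Hamiltonian.*

The dependence on the order of the graph can then be removed.

**Theorem 2.** *There is an absolute constant $C'$ such that every graph $G$ on at least three vertices that is $C'\log^2(2\alpha(G))$-tough is Hamiltonian.*

The conjecture with constant toughness remains open.

Aigner-Horev, Hefetz and Krivelevich [2, Theorem 3(a)] showed that Chvátal's conjecture would imply the following. If $\delta(G)$ is at least a large constant times $\alpha(G)$, and $p$ is at least a large constant times $\log n/(n\delta(G))$, then $G\cup\mathbb G(n,p)$ is asymptotically almost surely pancyclic. A separate short argument makes this unconditional.

**Theorem 3.** *Let $G$ have $n$ vertices and minimum degree $d\ge10^6\alpha(G)$, and put $\mu=\min\{\alpha(G),n/d\}$. Then $G\cup\mathbb G(n,p)$ is pancyclic with probability at least $1-600\mu\, e^{-pdn/5000}$.*

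This also contains Theorems 1(a) and 2(a) of [2]. For $\mu\to\infty$, the resulting order $p=\Theta(\log\mu/(dn))$ is best possible, by the disjoint unions of cliques in [2, Theorem 2(b)].

**Outline of the proof of Theorem 1.** A *switch* is a pair of paths that can be rerouted, on the same vertex set, so that their ends are paired differently. Rerouting merges two cycles if each contains one of the two paths. Related gadgets appear in the sorting networks of [9, 13]. We find switches of order $O(\log^2n)$ using only a bound on the independence number.

We then construct a set $T$ that is rich enough to complete a path system to a 2-factor, yet sparse enough for each of its vertices to receive its own switch. We thread one path of every switch onto a single cycle. The remaining vertices are covered by cycles that all meet $T$, and the switches merge these cycles into the first one.

## 2. Tools

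We write $N(X)=\bigcup_{x\in X}N(x)$; this set may meet $X$. A noncomplete $t$-tough graph is $2t$-connected. It also satisfies
$$|N(J)|\ge t|J|\quad\text{for every independent set }J, \tag{1}$$
since deleting $N(J)$ isolates the vertices of $J$.

We use the theorems of Hall and Tutte, Chernoff's inequality, and Turán's bound that $H$ has average degree at least $|H|/\alpha(H)-1$. We also use the following results.

* **Sampling** (Christoph, Hunter and Sudakov; a special case of [6, Theorem 1.2]). For every $p_0>0$ there are $\varepsilon_0>0$ and $n_0$ with the following property. Let $G$ be $t$-tough on $n\ge n_0$ vertices, with $t\ge\log^2n$. Keep each vertex independently with probability $p\ge p_0$. Then the induced subgraph is $\varepsilon_0t$-tough with probability at least $1-2^{-\varepsilon_0t}$.
* **Factors** (Enomoto, Jackson, Katerinis and Saito [10]). A $d$-tough graph on $n\ge d+1$ vertices, with $dn$ even, has a $d$-regular spanning subgraph.
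* **Gallai's theorem** [11]. For $X\subseteq V(H)$, an *$X$-path* has two distinct ends in $X$ and no interior vertex in $X$. The maximum number of vertex-disjoint $X$-paths equals
$$\min_{S\subseteq V(H)}\Big(|S|+\sum_{K}\big\lfloor |X\cap K|/2\big\rfloor\Big),$$
where $K$ runs over the components of $H-S$.
* **Mader's theorem** [16]. A graph of average degree at least $4k$ has a $k$-connected subgraph.
* **The Chvátal–Erdős theorem** [8]. An $\alpha(G)$-connected graph $G$ on at least three vertices is Hamiltonian.

We also need the *exchange* from [8]. Let $K$ be a connected subgraph disjoint from an oriented cycle. Let $X$ be a set of more than $\alpha(G)$ vertices of the cycle, each with a neighbour in $K$. Then some $x,y\in X$ have adjacent successors $x^+,y^+$. Replace $xx^+$ and $yy^+$ by $x^+y^+$ and an $x$–$y$ path through $K$. This gives a longer cycle containing every vertex of the old one.

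### A selection lemma

The next lemma is a variant of a theorem of Aharoni and Berger [1]. We prove it by adapting Haxell's argument [12].

**Lemma 4.** *Let each element of a finite matroid have a nonempty set of resources. Say that two elements conflict if they share a resource. Let $\rho\ge0$ be an integer. Suppose that for every $q\ge1$, every independent set $J$ of size $\rho-q$, and every set $\mathcal B$ of at most $2q$ elements, some element outside the closure $\operatorname{cl}(J)$ conflicts with no member of $\mathcal B$. Then there is a conflict-free independent set of size $\rho$.*

*Proof.* Suppose that the largest conflict-free independent sets have size less than $\rho$. Consider such a largest set $I$ and a sequence of elements $e_1,\dots,e_k$, where $k\ge0$. Let $Y_i$ be the set of members of $I$ that conflict with $e_i$, and put $I_i=I\setminus(Y_1\cup\dots\cup Y_i)$, with $I_0=I$. Call $(I;e_1,\dots,e_k)$ a *configuration* if, for every $i$,

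* $e_i\notin\operatorname{cl}(I_{i-1})$, and
* $e_i$ conflicts with no member of $\{e_1,\dots,e_{i-1}\}\cup Y_1\cup\dots\cup Y_{i-1}$.

In a configuration the $e_i$ are distinct and lie outside $I$, and the $Y_i$ are pairwise disjoint. Choose a configuration whose *signature* $(|Y_1|,\dots,|Y_k|,\infty)$ is lexicographically least.

Suppose that all $Y_i$ are nonempty. Then $q=\rho-|I_k|>\sum|Y_i|\ge k$. Apply the hypothesis with $J=I_k$ and $\mathcal B=\{e_1,\dots,e_k\}\cup\bigcup Y_i$. The resulting element extends the configuration and decreases its signature, a contradiction.

Hence some $Y_j$ is empty. Then $I+e_j$ is conflict-free, so it contains a circuit $O$ through $e_j$. Since $e_j\notin\operatorname{cl}(I_{j-1})$, this circuit meets some $Y_i$ with $i<j$. Take the least such $i$, choose $y\in O\cap Y_i$, and put $I'=I+e_j-y$. This set is independent and conflict-free.

For $g<i$ we have $O\subseteq I_g+e_j$, so $\operatorname{cl}(I_g+e_j-y)=\operatorname{cl}(I_g)$. Also, $e_j$ conflicts with none of $e_1,\dots,e_i$. Thus $(I';e_1,\dots,e_i)$ is a configuration with conflict sets $Y_1,\dots,Y_{i-1},Y_i-y$. Its signature is smaller, a contradiction. ∎

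For a partition matroid this gives a form of Haxell's theorem.

**Corollary 5.** *Let $\mathcal E_x$, for $x$ in a finite set $X_0$, be disjoint finite families of objects with nonempty resource sets. Suppose that for every nonempty $X\subseteq X_0$ and every set $\mathcal B$ of at most $2|X|$ objects, some member of $\bigcup_{x\in X}\mathcal E_x$ conflicts with no member of $\mathcal B$. Then one can choose an object from each family without conflicts.*

## 3. Small switches

A *switch* consists of a vertex set, four distinct vertices in it called *ports*, and two *states*. Each state is a partition of the vertex set into two paths whose four ends are the ports. The two states must pair the ports differently.

**Lemma 6.** *Let $n\ge4$ and $\ell=\lceil\log n\rceil$. Every nonempty graph $H$ with $14\ell\,\alpha(H)\le|H|\le n$ contains a switch on at most $18\ell^2$ vertices.*

*Proof.* Put $\alpha=\alpha(H)$. We use the following fact twice.

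$(*)$ A graph with $r$ vertices, where $1\le r\le n$, and at least $2r$ edges has a cycle of length at most $2\ell$.

Indeed, such a graph has a subgraph of minimum degree at least 3. Without a cycle of length at most $2\ell$, a ball of radius $\ell$ in this subgraph would have more than $n$ vertices.

We remove disjoint sets $M_1,\dots,M_\ell$ from $H$ in turn, using the greedy spanner idea of [3]. At step $i$, take a maximal independent set $I$ of the current graph. For every other current vertex $v$, choose a neighbour $\varphi(v)\in I$. Start with the empty graph $\Gamma$ on $I$, and go through the current edges $uv$ with $u,v\notin I$. Add the edge $\varphi(u)\varphi(v)$ to $\Gamma$ if its ends are at distance at least $2\ell$ in $\Gamma$, and in that case mark $u$ and $v$. Let $M_i$ consist of $I$ and the marked vertices.

The graph $\Gamma$ has no cycle of length at most $2\ell$. By $(*)$ it has fewer than $2|I|$ edges, so $|M_i|\le5\alpha$.

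Let $H^*=H-\bigcup M_i$. For each step $i$ and each edge $uv$ of $H^*$, the vertices $\varphi(u),\varphi(v)$ are at distance less than $2\ell$ in $\Gamma$. They are therefore at distance less than $6\ell$ in $H[M_i]$. This gives:

$(**)$ For every $i$, any two vertices at distance at most 3 in $H^*$ are joined by a path with at most $18\ell$ interior vertices, all in $M_i$.

We have $|H^*|\ge9\alpha$, so $H^*$ has average degree at least 8. It thus has a bipartite subgraph with at least $2|H^*|$ edges. By $(*)$, it contains an even cycle $v_1\dots v_{2g}$ with $2\le g\le\ell$.

Call a sequence $(w_1,\dots,w_{2r})$ of distinct vertices a *port sequence* of a set $X$ if $X$ has two partitions into paths: one with end pairs $w_1w_2,\dots,w_{2r-1}w_{2r}$, and one with end pairs $w_2w_3,\dots,w_{2r}w_1$. The two perfect matchings of our cycle show that $(v_1,\dots,v_{2g})$ is a port sequence of its vertex set.

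If $r\ge3$, add to both partitions a $w_1$–$w_3$ path with interior outside $X$. In the first partition this creates a $w_2$–$w_4$ path, and in the second a $w_{2r}$–$w_2$ path. So $(w_2,w_4,w_5,\dots,w_{2r})$ is a port sequence of the enlarged set.

Apply this operation $g-2$ times. The pairs to be joined are $v_1v_3,\ v_2v_5,\ v_4v_7,\ v_6v_9,\dots$, each at distance at most 3 on the cycle. By $(**)$, we can join the $i$th pair through $M_i$. Four ports remain, so we have a switch. Its order is at most $2\ell+18\ell(\ell-2)\le18\ell^2$. ∎

## 4. Proof of Theorem 1

Let $G=(V,E)$ be $t$-tough with $t\ge C\log^2n$. We may assume that $G$ is not complete. Then $n>2t$, so $n$ is large when $C$ is large. Put
$$\ell=\lceil\log n\rceil,\qquad s=20\ell^2,\qquad L=32(\ell+1).$$
The constant $\varepsilon$ below does not depend on $C$. We may therefore assume that $\varepsilon t$ exceeds any fixed multiple of $\ell^2$.

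### 4.1. A random partition

**Lemma 7.** *There are an absolute constant $\varepsilon>0$ and a partition of $V$ into sets $W,R,A_1,\dots,A_{96},D_1,\dots,D_L$ with the following properties.*

* **(P1)** *All the graphs $G[A_j]$ and $G[R\cup D_j]$ are $\varepsilon t$-tough.*
* **(P2)** *Every independent set $J$ has at least $\varepsilon t|J|$ neighbours in each of $W,A_1,\dots,A_{96}$, and at least $|J|$ neighbours in each $D_j$.*
* **(P3)** *For every $Z\subseteq W$, at most $10|Z|$ vertices have fewer than $\varepsilon t$ neighbours in $W\setminus Z$.*

*Proof.* Assign the vertices independently. Use probability $1/4$ for each of $W$ and $R$, probability $1/384$ for each $A_j$, and probability $1/(4L)$ for each $D_j$. Take $\varepsilon=\min\{\varepsilon_0,1/768\}$, where $\varepsilon_0$ comes from the sampling theorem with $p_0=1/384$. Then (P1) holds with probability $1-o(1)$.

By (1), the expected number of neighbours of an independent set $J$ in any given class is at least $t|J|/(4L)\ge100|J|\log n$. The probability of getting less than half the expectation is at most $n^{-12|J|}$. A union bound gives (P2) with probability $1-o(1)$.

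For (P3), fix in advance a $d$-regular spanning subgraph $H$, where $d$ is even and $t/2\le d\le t$. With probability $1-o(1)$, every vertex has at least $d/5$ neighbours in $W$ in the graph $H$. A vertex with fewer than $\varepsilon t$ neighbours in $W\setminus Z$ then sends at least $d/10$ edges of $H$ to $Z$. There are at most $10|Z|$ such vertices. ∎

Fix this partition, and put $A=\bigcup A_j$. Call a set $X$ *$\sigma$-expanding* if
$$|N(X')\cap W|\ge\sigma|X'|\quad\text{for all }X'\subseteq X.$$
Independent sets are $\varepsilon t$-expanding. A union of $r$ sets that are $\sigma$-expanding is $(\sigma/r)$-expanding.

### 4.2. Disjoint trees of bounded degree

**Lemma 8.** *Let $h,\sigma$ be positive integers with $1400h\sigma\le\varepsilon t$. For $j\in[h]$, let $\emptyset\ne Y_j\subseteq U_j\subseteq V\setminus W$. Suppose that:*

1. *$G[U_j]$ is $\varepsilon t$-tough;*
2. *$Y_i\cap U_j=\emptyset$ for $i\ne j$;*
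3. *$|N(J)\cap Y_j|\ge|J|$ for every independent set $J\subseteq U_j\setminus Y_j$.*

*Then there are vertex-disjoint trees $F_j\subseteq G[U_j]$ of maximum degree at most 32 such that $Y_j\subseteq V(F_j)$ and $\bigcup_j(V(F_j)\setminus Y_j)$ is $\sigma$-expanding.*

*Proof.* A *$j$-connector* consists of:

* a path in $G[U_j]$ with distinct ends $y,y'\in Y_j$ and at most four interior vertices, none in $Y_j$;
* two *tokens* $(y,i)$ and $(y',i')$, with $i,i'\in[32]$;
* for each interior vertex, a *reserved* set of $4\sigma$ of its neighbours in $W$.

Reserved sets of the same connector may overlap. The resources of a connector are its tokens, its interior vertices and its reserved vertices. Regard each connector as an edge $yy'$, take the graphic matroid of the resulting multigraph, and put $\rho=\sum_j(|Y_j|-1)$.

A conflict-free independent set of size $\rho$ forms a spanning tree on each $Y_j$. The corresponding paths form disjoint trees $F_j$, and the tokens bound their degrees by 32. Any set $X$ of interior vertices meets at least $|X|/4$ of the connectors, so it has at least $\sigma|X|$ neighbours in $W$. It therefore suffices to check the hypothesis of Lemma 4.

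Take a forest of $\rho-q$ connectors, where $q\ge1$, and a set $\mathcal B$ of at most $2q$ connectors. The components of the forest divide $Y_j$ into $m_j$ *classes*, and $\sum_j(m_j-1)=q$. Let $b_j$ be the number of $j$-connectors in $\mathcal B$.

The indices with $m_j-1<q/(2h)$ contribute less than $q/2$ to this sum. Those with $m_j-1<b_j/4$ contribute at most $q/2$. Hence we can fix $j$ such that $m=m_j$ satisfies
$$m-1\ge\max\{q/(2h),\,b_j/4\}.$$
In particular, $m\ge2$.

Let $Y^*$ consist of the vertices of $Y_j$ all of whose tokens are used by $\mathcal B$. Then
$$|Y^*|\le 2b_j/32\le(m-1)/4.$$
Let $Z$ consist of the vertices of $U_j\setminus Y_j$ that are interior to a member of $\mathcal B$, or that have fewer than $4\sigma$ neighbours in $W$ not reserved by $\mathcal B$. At most $32\sigma q$ vertices are reserved by $\mathcal B$, so (P3) gives
$$|Z|\le8q+320\sigma q\le656h\sigma(m-1).$$

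Put $G'=G[U_j]-Z-Y^*$. At least $m-|Y^*|$ classes still have a vertex in $G'$. If two classes are at distance at most 5 in $G'$, take a shortest path between distinct classes. It has no interior vertex in $Y_j$. We can give it tokens and reserved sets not used by $\mathcal B$, and this is the required connector.

Suppose, then, that distinct classes are at distance at least 6 in $G'$. Call a class *open* if $G'$ contains a path from it to another class. For each open class, choose a vertex at distance exactly 2 from it in $G'$. This vertex is at distance at least 4 from every other class. So it lies outside $Y_j$, and all its neighbours in $Y_j$ belong to $Y^*$. The chosen vertices are distinct and pairwise nonadjacent, since otherwise two classes would be at distance at most 5. By condition 3, there are at most $|Y^*|$ open classes.

Each surviving class that is not open meets a component of $G'$ that meets no other class. Thus
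$$c(G')\ge m-2|Y^*|\ge(m+1)/2>1.$$
Toughness gives $|Z|+|Y^*|\ge\varepsilon t(m+1)/2\ge700h\sigma(m+1)$. This contradicts the bounds on $|Z|$ and $|Y^*|$. ∎

We will use the fact that deleting $a$ vertices from one of these trees leaves at most $1+31a$ components.

**Lemma 9.** *Any family of at least two vertex-disjoint paths in $G[W]$, each with at least one edge, is contained in a cycle whose other vertices lie in $R\cup D_1\cup\dots\cup D_L$.*

*Proof.* Apply Lemma 8 with $h=L$, $\sigma=1$, $U_j=R\cup D_j$ and $Y_j=D_j$. Divide the trees into $\ell+1$ groups of 32.

Let $U$ be the vertex set of one group, and let $X$ be any set of even size disjoint from $U$. We claim that $H=G[U\cup X]$ has $|X|/2$ disjoint $X$-paths.

Given $S\subseteq V(H)$, choose a tree $F_j$ in the group with $a=|S\cap V(F_j)|\le|S|/32$. At most $1+31a$ components of $H-S$ meet $F_j$. Choose one vertex from each other component. These vertices form an independent set whose neighbours in $D_j$ all lie in $S$. By (P2), there are at most $a$ of them. Thus $c(H-S)\le1+|S|$, and the expression in Gallai's theorem is at least
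$$|S|+\frac{|X|-|S|-(1+|S|)}2=\frac{|X|-1}2.$$
Since $|X|$ is even, the claim follows.

If we currently have $r$ paths, choose one end from each of $2\lfloor r/2\rfloor$ of them, and pair these ends through an unused group. This leaves $\lceil r/2\rceil$ paths. After at most $\ell$ rounds there is one path. Join its ends through the last group. ∎

### 4.3. The set $T$

**Lemma 10.** *There is a set $T\subseteq A$ with $|T|\ge2$ such that:*

* **(T1)** *every independent set $J\subseteq A\setminus T$ has at least $6|J|$ neighbours in $T$;*
* **(T2)** *$c(G[T]-S)\le1+|S|/2$ for every $S\subseteq T$;*
* **(T3)** *$T$ is $4s$-expanding.*

*Proof.* If $I$ is a maximum independent set of a graph and $J$ is an independent set of that graph disjoint from $I$, then
$$|N(J)\cap I|\ge|J|, \tag{2}$$
because $(I\setminus N(J))\cup J$ is independent.

Remove a maximum independent set from $G[A]$, then one from what remains, and so on, six times in all. Let $T_0$ be the union of the six sets. By (2),
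$$|N(J)\cap T_0|\ge6|J|\quad\text{for every independent }J\subseteq A\setminus T_0. \tag{3}$$

Put $\sigma=800s$. For each $j\in[96]$, we find an injection $f_j:T_0\to A_j$ such that $f_j(x)\in N(x)$ and $f_j(T_0)$ is $\sigma$-expanding. Use Corollary 5. An object for $x\in T_0$ is a neighbour $u\in A_j$ of $x$ together with $\sigma$ neighbours of $u$ in $W$. These $\sigma+1$ vertices are its resources.

A nonempty set $X\subseteq T_0$ contains an independent set of size at least $|X|/6$. It therefore has at least $\varepsilon t|X|/6$ neighbours $u\in A_j$. By (P3), any $2|X|$ objects rule out at most $2|X|+20\sigma|X|$ choices of $u$. This is less than $\varepsilon t|X|/6$, so Corollary 5 supplies $f_j$.

Let $I_j$ be a maximum independent set of $G[A_j]$. Apply Lemma 8 with $h=96$, $U_j=A_j$ and $Y_j=I_j\cup f_j(T_0)$. Its third condition follows from (2). With the resulting trees, define
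$$T=T_0\cup V(F_1)\cup\dots\cup V(F_{96}).$$

Property (T1) follows from (3). The set $T$ is the union of $6+96$ independent sets, the 96 sets $f_j(T_0)$, and the set $\bigcup_j(V(F_j)\setminus Y_j)$. These 199 sets are all $\sigma$-expanding, which proves (T3).

For (T2), choose $j$ with $a=|S\cap V(F_j)|\le|S|/96$. We count the components of $G[T]-S$.

* At most $1+31a$ components meet $F_j$.
* At most $a$ components miss $F_j$ but meet $T_0$. Indeed, if such a component contains $x\in T_0$, then $f_j(x)\in S$, and $f_j$ is injective.
* At most $|S|/6$ components miss $T_0$. To see this, apply (3) to a set containing one vertex from each of them.

The total is at most $1+32a+|S|/6\le1+|S|/2$. ∎

### 4.4. A switch for every vertex of $T$

For $x\in T$, an *$x$-switch* is obtained from a switch in $G[W]$ by adding to both states a path from one port to $x$. The interior of this path must lie in $W$ and avoid the switch. We require that at most $s$ vertices of $W$ are used in total. The result is a switch with $x$ as a port. In each state, the path ending at $x$ has at least two edges.

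**Lemma 11.** *There are pairwise vertex-disjoint $x$-switches, one for each $x\in T$.*

*Proof.* Use Corollary 5, with the vertices in $W$ as resources. Let $\emptyset\ne X\subseteq T$, and let $Z\subseteq W$ satisfy $|Z|\le2s|X|$. It suffices to find, for some $x\in X$, an $x$-switch avoiding $Z$.

Define breadth-first layers by $W_0=\emptyset$, $W_1=(N(X)\cap W)\setminus Z$, and
$$W_{i+1}=(N(W_i)\cap W)\setminus(Z\cup W_1\cup\dots\cup W_i)\qquad(i\ge1).$$
By (T3), $|W_1|\ge2s|X|\ge|Z|$. Also,
$$N(W_i)\cap W\subseteq Z\cup W_{i-1}\cup W_i\cup W_{i+1}. \tag{4}$$

Suppose that none of $W_1,\dots,W_\ell$ contains a switch of order at most $18\ell^2$. By Lemma 6, each of these layers $W_i$ contains an independent set of size at least $|W_i|/(14\ell)$. By (P2),
$$|N(W_i)\cap W|\ge\frac{\varepsilon t}{14\ell}|W_i|\ge5|W_i|.$$
Induction using (4) gives $|W_{i+1}|\ge2|W_i|$ for $1\le i\le\ell$. Then $|W_{\ell+1}|>n$, which is impossible.

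So some $W_i$ with $i\le\ell$ contains such a switch. Join one of its ports to $X$ through $W_{i-1},\dots,W_1$. In total this uses at most $18\ell^2+\ell\le s$ vertices of $W$. ∎

### 4.5. The Hamilton cycle

Fix the switches from Lemma 11, and fix one state of each. In the $x$-switch, let $Q_x$ be the path ending at $x$ and let $P_x$ be the other path. By Lemma 9, there is a cycle $C_0$ that contains every $P_x$ and avoids $A$ and every $Q_x$.

**Claim.** *The vertices outside $C_0$ can be partitioned into cycles, each containing at least one of the paths $Q_x$.*

*Proof.* We build a spanning linear forest of $G-V(C_0)$. A vertex of degree $i$ in the forest has $2-i$ *slots*. Thus every path has two slots, including a path with one vertex. The neighbours of a slot are the neighbours of its vertex in $G$.

*Step 1.* Start with the paths $Q_x$. Add every other vertex outside $A\cup V(C_0)$ as a one-vertex path. As long as two distinct paths have adjacent ends, both outside $A$, join them by that edge.

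*Step 2.* Any set $X$ of slots outside $A$ now meets at least $|X|/2$ paths. Choosing one slot of $X$ from each such path gives an independent set. By (P2), $X$ has at least $6|X|$ neighbours in $A$. Hall's theorem therefore assigns six neighbours in $A$ to each slot outside $A$, with no vertex assigned twice.

If a slot has an assigned neighbour in $A\setminus T$, extend its path to one such neighbour. Otherwise call the slot *stuck*. A stuck slot has six private neighbours in $T$.

*Step 3.* Add the unused vertices of $A\setminus T$ as one-vertex paths. As long as two distinct paths have adjacent ends, both in $A\setminus T$, join them.

The forest now spans $G-V(C_0)$, and each vertex of $T$ has exactly one slot. Let $\Sigma$ be the set of all other slots. Given $X\subseteq\Sigma$, let $X_1$ be its stuck slots and $X_2$ its slots in $A\setminus T$. The vertices of $X_2$ include an independent set of size at least $|X_2|/2$. By (T1),
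$$|N(X)\cap T|\ge\max\{6|X_1|,\,3|X_2|\}\ge2|X|. \tag{5}$$

Form a graph $\Gamma$ on $T\cup\Sigma$ by taking $G[T]$ and joining each slot in $\Sigma$ to its neighbours in $T$. Its order is twice the number of paths, and hence even.

Let $S\subseteq V(\Gamma)$. By (T2), at most $1+|S|/2$ components of $\Gamma-S$ meet $T$. The other components are single slots with all their neighbours in $S$. By (5), there are at most $|S|/2$ of them. So $c(\Gamma-S)\le1+|S|$. The number of odd components has the same parity as $|S|$, and is therefore at most $|S|$. By Tutte's theorem, $\Gamma$ has a perfect matching.

Add the corresponding edges of $G$ to the forest. They are distinct, because each has an end in $T$ and each vertex of $T$ is matched once. None is already in the forest: the forest neighbour of $x\in T$ is interior to $Q_x$ and so has no slot. We obtain a 2-factor of $G-V(C_0)$. Every cycle in it contains an added edge, hence some $x\in T$, and hence the path $Q_x$. ∎

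For each cycle in the claim, choose one path $Q_x$ on it. Change the states of the chosen switches one at a time.

Just before the $x$-switch is changed, $P_x$ lies on the cycle grown from $C_0$ and $Q_x$ lies on a different cycle. The other state consists of two paths, each joining an end of $P_x$ to an end of $Q_x$, and it covers the same vertices. The change therefore merges these two cycles. It leaves the paths of all other switches intact.

After all the changes, a single cycle covers $V$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Fix a positive integer $a$, and put $t=\lceil36C\log^2(2a)\rceil$, where $C\ge1$ is the constant of Theorem 1. Suppose that some non-Hamiltonian $t$-tough graph $G$ has at least three vertices and $\alpha(G)\le a$. Choose one with the least number $n$ of vertices. We show that $n\le(2a)^6$. Then $t\ge C\log^2n$, contradicting Theorem 1.

The graph $G$ is not complete, so it is $2t$-connected. The Chvátal–Erdős theorem gives $2t<a$. Put
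$$k=ta\le a^2/2,\qquad r=(k^2+k)a.$$
Greedy selection of an independent set shows that at most $a(a+1)$ vertices have degree at most $a$. Let $X$ be the set of the other vertices.

Let $v\in X$. If $G-v$ were Hamiltonian, the exchange from Section 2 would give a Hamilton cycle of $G$. By minimality, $G-v$ is therefore not $t$-tough. Choose $S\subseteq V(G)\setminus\{v\}$ such that $c(G-v-S)\ge2$ and
$$|S|<t\,c(G-v-S)\le k.$$
Put $S_v=S\cup\{v\}$, so that $|S_v|\le k$. The vertex $v$ has neighbours in at least two components of $G-S_v$, since otherwise $S$ would violate the toughness of $G$.

Suppose that $|X|\ge(4r+1)a$. By Turán's bound and Mader's theorem, there is a set $B\subseteq X$ with $G[B]$ being $r$-connected. In particular, $|B|>r$. For each $v\in B$, the set $B\setminus S_v$ lies in one component of $G-S_v$. So we can choose a neighbour $x_v$ of $v$ in a component $K_v$ of $G-S_v$ that misses $B$.

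All neighbours of $K_v$ in $B$ lie in $S_v$. In particular, $x_v$ has at most $k$ neighbours in $B$, so the map $w\mapsto x_w$ is at most $k$-to-one.

Fix $v\in B$, and suppose that $x_w$ is equal or adjacent to $x_v$. Then either $x_w\in S_v$, or $x_w\in K_v$ and hence $w\in S_v$. There are at most $k^2+k$ such vertices $w$, including $v$. Greedy selection among the $x_v$ now gives an independent set of size at least $|B|/(k^2+k)>a$, a contradiction.

Hence $n\le a(a+1)+(4r+1)a\le(2a)^6$. Theorem 2 follows with $C'=36C+1$. ∎

## 6. Proof of Theorem 3

We use two further results, as in [2].

* Thomas and Wollan [19]: in a $10r$-connected graph, any $r$ disjoint pairs of vertices can be joined by vertex-disjoint paths.
* Keevash and Sudakov [15]: a Hamiltonian graph $H$ with $\delta(H)\ge600\alpha(H)$ is pancyclic.

By the second result it suffices to find a Hamilton cycle. Put $\alpha=\alpha(G)$ and $k=\lfloor d/1000\rfloor\ge1000\alpha$.

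**Blocks.** A *block* is a set of at least $4k$ vertices that induces a $k$-connected subgraph of $G$. Choose disjoint blocks $B_1,\dots,B_m$ with union $U$ as large as possible and, subject to this, with $m$ as small as possible. By Mader's theorem, $m\ge1$ and every nonempty subgraph of $G-U$ has average degree less than $16k$.

We claim that $m\le2\alpha$. Take a maximal matching of edges between distinct blocks. At most $\alpha$ blocks contain an unmatched vertex. If $m>2\alpha$, the matching therefore has at least $km$ edges. Regard it as a multigraph on the blocks.

A multigraph with more than $(k-1)(m-1)$ edges on $m$ vertices has a $k$-edge-connected subgraph on at least two vertices, as repeated splitting along smaller cuts shows. The union of the corresponding blocks is itself a block: deleting fewer than $k$ vertices leaves each block connected and destroys fewer than $k$ matching edges. This contradicts the choice of $m$. Hence
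$$m\le\min\{2\alpha,\,n/(4k)\}\le300\mu.$$

Call a vertex *good* if it lies in $U$ or has at least $d/2$ neighbours in $U$. At most $32kn/d\le0.04n$ vertices are not good.

**Links.** Give each pair of vertices an independent Poisson clock of rate 1, and add the pair as an edge when its clock rings. The edges added by time $p$ can be coupled to lie in $\mathbb G(n,p)$.

A *link* is a path of length 1 or 2 between distinct blocks, with no interior vertex in $U$. We build two spanning trees on the set of blocks, one after the other, using pairwise vertex-disjoint links as edges. At most $6m\le k/2$ vertices are ever used.

Suppose that the current forest has $g\ge2$ components. Assign each unused good vertex to a block: its own block if it lies in $U$, and otherwise a block containing an unused neighbour of it. At least $0.9n$ vertices are assigned.

All but at most one of the components receive at most half of these vertices. For each such component, take an unused vertex $u$ in one of its blocks and a vertex $w$ assigned outside it. There are at least $3k$ choices for $u$ and at least $0.45n$ choices for $w$. A ring of the clock of $uw$ supplies a new link between two components. There are thus at least $(g-1)kn/2$ useful unordered pairs.

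The time needed for one tree is therefore stochastically dominated by a sum of independent exponential variables with rates $ikn/2$, for $1\le i<m$. This sum is distributed as the maximum of $m-1$ independent exponential variables of rate $kn/2$. So both trees are complete by time $p$, except with probability at most
$$2m\,e^{-pkn/4}\le600\mu\,e^{-pdn/5000}.$$

**The cycle.** Assume that both trees are complete. If $m\ge2$, add to the first tree a subset of the second that makes all degrees even, and take an Euler tour. (This standard use of two trees also appears in [18].) The tour arranges the link ends in each block into at most $m$ pairs. Join these pairs inside the blocks by the Thomas–Wollan theorem. We obtain a cycle with an edge in every block. If $m=1$, take any cycle in $B_1$.

Among cycles that consist of these same links and of edges inside blocks, with an edge in every block, choose a longest one $C_1$. Suppose that some $G[B_i]-V(C_1)$ has a component $K$.

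If every vertex of $B_i\cap V(C_1)$ has a neighbour in $K$, replace an edge of $C_1$ inside $B_i$ by a path through $K$. Otherwise, connectivity gives $K$ at least $k$ neighbours in $B_i\cap V(C_1)$. At least $k-2m>\alpha$ of them have their successor in $B_i$, so the exchange from Section 2 applies inside $B_i$. Both cases contradict the choice of $C_1$. Thus $C_1$ covers $U$.

Finally, take a longest cycle $C_2$ covering $U$ in the perturbed graph. Any component of $G-V(C_2)$ has a vertex with fewer than $16k$ neighbours in that component. This vertex has more than $d-16k>\alpha$ neighbours on $C_2$, so the exchange would lengthen $C_2$. Hence $C_2$ is a Hamilton cycle. ∎
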